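\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\ST}{\mu_{\mathrm{ST}}}

\title{A short proof of the effective Sato--Tate theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Thorner's effective Sato--Tate theorem for non-CM newforms of any level, including its bounds in the Linnik range. The proof starts from the automorphy theorem of Newton and Thorne and uses neither Rankin--Selberg $L$-functions nor Tur\'an's power sums. It also improves the rate of convergence from $(\log x)^{-1/2+o(1)}$ to $(\log x)^{-1+o(1)}$.
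\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $f\in S_k^{\mathrm{new}}(\Gamma_0(q))$ be a newform of weight $k\geq2$ and trivial nebentypus, without complex multiplication (CM). By Deligne's bound, its Hecke eigenvalue at a prime $p\nmid q$ has the form $2p^{(k-1)/2}\cos\theta_p$ with $\theta_p\in[0,\pi]$. For $I=[\alpha,\beta]\subseteq[0,\pi]$, put
\[
\pi_{f,I}(x)=\#\{p\leq x\colon p\nmid q,\ \theta_p\in I\},\qquad \mu=\ST(I)=\frac{2}{\pi}\int_I\sin^2\theta\,d\theta.
\]
The Sato--Tate conjecture, now a theorem of Barnet-Lamb, Geraghty, Harris, and Taylor \cite{BGHT}, states that $\pi_{f,I}(x)/\pi(x)\to\mu$. We are concerned with the rate of convergence. Unless we say otherwise, implied constants and the constants $c,c_1,c_2,\ldots$ are positive, absolute, and effective.

Newton and Thorne \cite{NT} proved that all symmetric powers of $f$ are automorphic. From this, Thorner \cite[Thm 1.1]{T21} deduced that
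\begin{equation}\label{eqn:old1}
|\pi_{f,I}(x)-\mu\pi(x)|\ll\pi(x)\frac{\log(kq\log x)}{\sqrt{\log x}},\qquad x\geq3,
\end{equation}
and, when $\mu>0$, that
\begin{equation}\label{eqn:old2}
\pi_{f,I}(x)\asymp\mu\pi(x),\qquad x\geq(kq/\mu)^{c\log(e/\mu)/\mu^2}.
\end{equation}
These estimates sharpened \cite{T14} and \cite{LOT}. Thorner's proof obtains a zero-free region from Rankin--Selberg convolutions of isobaric sums and excludes exceptional zeros by a second argument. It then reworks the log-free zero density estimate of Soundararajan and Thorner \cite{ST}, which follows Gallagher \cite{Gallagher} in applying Tur\'an's power sum method to high derivatives of $L'/L$.

Hoey, Iskander, Jin, and Trejos Su\'arez \cite{HIJT} proved an explicit form of \eqref{eqn:old1} without a density estimate, for squarefree levels and for elliptic curves. This does not yield \eqref{eqn:old2}, since \eqref{eqn:old1} is trivial when $x$ is a fixed power of $kq$. Extensions to Hilbert modular forms appear in \cite{T24}. We give a short proof of both \eqref{eqn:old1} and \eqref{eqn:old2}, in the following stronger form.

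\begin{theorem}\label{thm:main}
There exist constants $c_1$ and $c_2$ such that for all $f$ and $I$ as above,
\begin{equation}\label{eqn:st1}
|\pi_{f,I}(x)-\mu\pi(x)|\leq c_1\pi(x)\frac{\log(kq\log x)\log\log x}{\log x},\qquad x\geq3,
\end{equation}
and, when $\mu>0$,
\begin{equation}\label{eqn:st2}
\tfrac12\mu\pi(x)\leq\pi_{f,I}(x)\leq\tfrac32\mu\pi(x),\qquad x\geq(kq/\mu)^{c_2\log(e/\mu)/\mu}.
\end{equation}
\end{theorem}

\begin{remark}
Since $\mu\leq1$, \eqref{eqn:st2} contains \eqref{eqn:old2}. If $E=\log(kq\log x)/\sqrt{\log x}$, then \eqref{eqn:st1} and the trivial bound give $|\pi_{f,I}(x)/\pi(x)-\mu|\leq\min\{1,c_1E^2\}\leq\sqrt{c_1}E$, which is \eqref{eqn:old1}. We do not treat the results of \cite{T21} on pairs of newforms, or those which assume GRH.
\end{remark}

\begin{remark}
The proof in \cite{T21} uses that $\Sym^mf$ has conductor $q^{O(m)}$. The later papers \cite{HIJT,T24} rely on this bound only for squarefree levels and elliptic curves. We therefore prove it for every level in Lemma \ref{lem:conductor}.
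\end{remark}

\section{Proof of Theorem \ref{thm:main}}

\subsection{Reduction to a prime number theorem}

The Chebyshev polynomials $U_m$ are defined by $U_m(\cos\theta)=\sin((m+1)\theta)/\sin\theta$. They satisfy $|U_m(\cos\theta)|\leq U_m(1)=m+1$, and the functions $U_m(\cos\theta)$ are orthonormal for $\ST$. As in \cite{RT,T21}, it is enough to bound their sums over primes.

\begin{proposition}\label{prop:PNT}
There exists a constant $c_3\geq20$ such that if $M\geq2$ is an integer and
\begin{equation}\label{eqn:range}
\log x\geq c_3M(\log M)\log(kqM),
\end{equation}
then
\[
\sum_{\substack{p\leq x\\p\nmid q}}U_m(\cos\theta_p)\ll\frac{\pi(x)}{M^2},\qquad1\leq m\leq M.
\]
\end{proposition}

Observe that \eqref{eqn:range} implies $x\geq(kqM)^{20}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Selberg's construction \cite[Ch.~1]{Montgomery} gives trigonometric polynomials $S^\pm$ of degree at most $M$ with $S^-\leq\mathbf1_I\leq S^+$ on $\R/2\pi\mathbb Z$ and $\int_0^{2\pi}|S^\pm-\mathbf1_I|\,d\theta=2\pi/(M+1)$. Write
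\[
R^\pm(\theta)=S^\pm(\theta)+S^\pm(-\theta)=\sum_{m=0}^Mr_m^\pm U_m(\cos\theta).
\]
Then $R^-\leq\mathbf1_I\leq R^+$ on $[0,\pi]$, the first inequality holding at $0$ and $\pi$ by continuity. Also $\int_0^\pi|R^\pm-\mathbf1_I|\,d\theta\ll1/M$. Since $r_m^\pm=\frac2\pi\int_0^\pi R^\pm(\theta)\sin((m+1)\theta)\sin\theta\,d\theta$, we have $r_0^\pm=\mu+O(1/M)$ and $r_m^\pm\ll1$.

Sum $R^\pm(\theta_p)$ over the primes $p\leq x$ not dividing $q$, of which there are $\pi(x)+O(\log q)$. By Proposition \ref{prop:PNT}, there is a constant $c_4\geq1$ such that
\begin{equation}\label{eqn:discrepancy}
|\pi_{f,I}(x)-\mu\pi(x)|\leq c_4\frac{\pi(x)}{M}\qquad\text{whenever \eqref{eqn:range} holds.}
\end{equation}
The choice $M=\lceil2c_4/\mu\rceil$ gives \eqref{eqn:st2}. For \eqref{eqn:st1}, take
\[
M=\Big\lfloor\frac{\log x}{c_3\log(kq\log x)\log\log x}\Big\rfloor.
\]
If $M<2$, then \eqref{eqn:st1} is trivial. Otherwise $2\leq M\leq\log x$, so \eqref{eqn:range} holds and \eqref{eqn:discrepancy} applies.
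\end{proof}

\subsection{Outline for the proof of Proposition \ref{prop:PNT}}

Section \ref{sec:properties} records the Hadamard identity \eqref{eqn:hadamard} for symmetric power $L$-functions. In Section \ref{sec:zeros}, we combine it with two inequalities which involve no arithmetic. The first is a polynomial inequality. It gives a zero-free region for real and complex zeros at once, and replaces the Rankin--Selberg theory. The second is a consequence of Green's identity. It turns Chebyshev's bound for primes into a log-free density estimate, and replaces the power sum method. Section \ref{sec:PNT} inserts these two results into the explicit formula.

\section{Properties of $L$-functions}\label{sec:properties}

Let $m\geq1$, and write $L_m(s)=L(s,\Sym^mf)$ and $s=\sigma+it$. By \cite[II, Thm A]{NT}, there is a cuspidal automorphic representation of $\mathrm{GL}_{m+1}(\mathbb A_{\mathbb Q})$ whose Langlands parameter at each place is the $m$-th symmetric power of that of $f$. We use the following standard consequences.

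\begin{enumerate}
\item[(A)] For $\sigma>1$, $L_m(s)$ is an absolutely convergent Euler product, and $-\frac{L_m'}{L_m}(s)=\sum_n\Lambda_m(n)n^{-s}$ with
\[
\Lambda_m(p^\ell)=U_m(\cos\ell\theta_p)\log p\quad(p\nmid q),\qquad|\Lambda_m(n)|\leq(m+1)\Lambda(n)\quad(n\geq1).
\]
The inequality holds because $f$ is tempered at every prime; see \cite[Thm 1]{Blasius} for $p\mid q$.

\item[(B)] Let $q_m$ be the conductor of $\Sym^mf$, and let $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. There are real numbers $\kappa_0,\ldots,\kappa_m\in[0,km]$ such that
\[
\xi_m(s)=q_m^{s/2}L_m(s)\prod_{j=0}^m\Gamma_\R(s+\kappa_j)
\]
is entire of order one and satisfies $\xi_m(s)=\pm\xi_m(1-s)$. See \cite{GJ}, and \cite{MS} or \cite[\S3]{CM} for the values of the $\kappa_j$.
\end{enumerate}

The next lemma bounds $q_m$ through the ramification filtration. Compare \cite[\S5]{Rouse}, which follows a suggestion of Serre.

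\begin{lemma}\label{lem:conductor}
We have $q_m\leq q^{m+1}$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the inertia group at $p$, with upper ramification subgroups $\mathcal I^u$. The conductor exponent of a Weil--Deligne representation $W$ with monodromy operator $N$ is (see \cite{Ulmer})
\[
a(W)=\codim(W^{\mathcal I}\cap\ker N)+\int_0^\infty\codim W^{\mathcal I^u}\,du.
\]
Let $W$ be the parameter of $f$ at $p$, so that $a(W)=\mathrm{ord}_p(q)$. If one of these codimensions is $0$ for $W$, then it is $0$ for $\Sym^mW$. Otherwise it is at least $1$ for $W$ and at most $m+1$ for $\Sym^mW$. Hence $a(\Sym^mW)\leq(m+1)a(W)$.
\end{proof}

Put $A_m=\log q_m+\sum_j\log(1+\kappa_j)$. By (B) and Lemma \ref{lem:conductor},
\begin{equation}\label{eqn:Am}
0\leq A_m\ll m\log(kqm).
\end{equation}
From now on, $\rho=\beta+i\gamma$ denotes a zero of $\xi_m$, and sums over zeros count multiplicity. We have $0\leq\beta\leq1$, and the Hadamard factorization gives $\re\frac{\xi_m'}{\xi_m}(s)=\sum_\rho\re\frac1{s-\rho}$ \cite[Thm 5.6]{IK}. For $1<\sigma\leq2$ and $\kappa\geq0$, Stirling's formula gives $2\re\frac{\Gamma_\R'}{\Gamma_\R}(s+\kappa)=\log(1+\kappa)+O(\log(2+|t|))$. Therefore
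\begin{equation}\label{eqn:hadamard}
2\sum_\rho\re\frac1{s-\rho}=A_m+2\re\frac{L_m'}{L_m}(s)+O(m\log(2+|t|)),\qquad1<\sigma\leq2.
\end{equation}
Every term on the left is positive.

\section{Zeros of $L$-functions}\label{sec:zeros}

\subsection{A zero-free region}

We use the positivity method of de la Vall\'ee Poussin, with the following polynomials.

\begin{lemma}\label{lem:poly}
For each $m\geq1$, there are polynomials $F=\sum_ja_jU_j$ and $G=\sum_jb_jU_j$ of degree $O(m^2)$, with all $a_j,b_j\geq0$, such that $|G|\leq F$ on $[-1,1]$ and
\[
F(1)\ll m,\qquad a_0\leq6/\pi,\qquad b_0=0,\qquad b_m=2.
\]
\end{lemma}

\begin{proof}
By the identity $U_iU_j=U_{|i-j|}+U_{|i-j|+2}+\cdots+U_{i+j}$, nonnegative combinations of the $U_j$ are closed under multiplication. If $m=2$, take $G=U_2(1+U_4)=2U_2+U_4+U_6$ and $F=\frac12(U_2^2+(1+U_4)^2)$, for which $a_0=\frac32$.

Now let $m\neq2$ and $K=4(m+1)^2$. Let
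\[
V(y)=\sum_{0\leq\ell<K}\binom{2\ell}{\ell}\Big(\frac y2\Big)^{2\ell}
\]
be the truncated Taylor series of $(1-y^2)^{-1/2}$, and take
\[
F=\tfrac98U_1^2V,\qquad G=U_1^2U_m=U_{m-2}+2U_m+U_{m+2}\qquad(U_{-1}=0).
\]
Since $U_1(y)=2y$, all $a_j$ are nonnegative. Also $F(1)\ll\sum_{\ell<K}(\ell+1)^{-1/2}\ll m$. The bound $V(\cos\theta)\leq1/\sin\theta$ gives
\[
a_0=\int_0^\pi F(\cos\theta)\,d\ST\leq\frac98\cdot\frac2\pi\int_0^\pi4\cos^2\theta\sin\theta\,d\theta=\frac6\pi.
\]

It remains to show that $|U_m|\leq\frac98V$ on $[-1,1]$. The Taylor coefficients of $V^2$ are nonnegative, and they agree with those of $(1-y^2)^{-1}$ in degrees below $2K$. Hence
\[
\Big(1-y^2+\frac1K\Big)V(y)^2\geq\Big(1-y^2+\frac1K\Big)\sum_{0\leq\ell<K}y^{2\ell}\geq(1-y^{2K})+y^{2K}=1.
\]
On the other hand, $(1-y^2+\frac1K)U_m(y)^2\leq1+(m+1)^2/K=\frac54<(\frac98)^2$.
\end{proof}

\begin{proposition}\label{prop:ZFR}
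Every zero $\beta+i\gamma$ of $\xi_m$ satisfies
\[
1-\beta\gg\frac1{m\log(kqm(2+|\gamma|))}.
\]
\end{proposition}

\begin{proof}
Put $\mathcal L=m\log(kqm(2+|\gamma|))$. For a polynomial $Q$ and $1<\sigma\leq2$, define
\[
D(s,Q)=\sum_{p\nmid q}\sum_{\ell\geq1}\frac{Q(\cos\ell\theta_p)\log p}{p^{\ell s}}.
\]
Then $D(\sigma,U_0)\leq-\frac{\zeta'}{\zeta}(\sigma)=\frac1{\sigma-1}+O(1)$. For $j\geq1$, (A) gives $D(s,U_j)=-\frac{L_j'}{L_j}(s)+O(j\log q)$. Thus, by \eqref{eqn:Am} and \eqref{eqn:hadamard},
\[
\re D(s,U_j)=-\sum_{\xi_j(\rho')=0}\re\frac1{s-\rho'}+O\big(j\log(kqj(2+|t|))\big).
\]
Take $F$ and $G$ from Lemma \ref{lem:poly}, and expand them in the $U_j$. Since $a_j,b_j\geq0$, we may discard all zeros except $\beta+i\gamma$ in $D(\sigma+i\gamma,U_m)$. As $|G|\leq F$ and $b_0=0$, we obtain
\[
0\leq D(\sigma,F)+\re D(\sigma+i\gamma,G)\leq\frac{6/\pi}{\sigma-1}-\frac2{\sigma-\beta}+c_5\mathcal L
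\]
for some $c_5\geq1$. To sum the error terms, we used that only $j\ll m^2$ occur and that
\[
\sum_j(a_j+b_j)(j+1)=F(1)+G(1)\leq2F(1)\ll m.
\]
Choose $\sigma=1+1/(25c_5\mathcal L)$. Since $\frac6\pi+\frac1{25}<\frac{39}{20}$, we find that $\sigma-\beta\geq\frac{40}{39}(\sigma-1)$. Hence $1-\beta\geq(\sigma-1)/39$.
\end{proof}

\begin{remark}
The double occurrence of $U_m$ in $U_1^2U_m$ is the device by which exceptional zeros are excluded in \cite{T21}, following \cite{GHL,HR}. The truncated binomial series goes back to Landau's work on bounded power series. The Rankin--Selberg method amounts to using a majorant $F$ that contains $U_m^2$, so that $F(1)\gg m^2$. Majorizing $|U_m|$ directly is what makes our region $m$ times wider than the one in \cite{T21}.
\end{remark}

\subsection{A log-free zero density estimate}

The left side of \eqref{eqn:hadamard} is a sum of Poisson kernels, and the right side is nearly constant in mean square. The next lemma shows that this leaves room for only a few zeros near the line $\sigma=1$.

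\begin{lemma}\label{lem:green}
Let $(z_j)$ be a finite or infinite sequence with $\re z_j>0$, and let $P(t)=2\sum_j\re\frac1{z_j-it}$. If $0\leq A<Y$, then
\[
\sum_j\frac{e^{-2Y\re z_j}}{|1+z_j|^2}\leq\frac1{2\pi(Y-A)}\int_\R\frac{(P(t)-A)^2}{1+t^2}\,dt.
\]
\end{lemma}

\begin{proof}
We may assume that the integral is finite. The partial sums of $P$ lie between $0$ and $P$, so by dominated convergence it suffices to treat a finite sequence. For $\re z\geq0$, put
\[
H(z)=e^{Az}\prod_j\frac{z-z_j}{z+\overline{z_j}},\qquad w(z)=\frac{e^{-Yz}}{1+z},\qquad\Phi=|H|^2-1-\log|H|^2\geq0.
\]
On the imaginary axis, $|H(it)|=1$ and $\frac{H'}{H}(it)=A-P(t)$. Since $v-1-\log v$ has a double zero at $v=1$, both $\Phi$ and $\nabla\Phi$ vanish on that axis. In the half-plane, as distributions,
\[
\Delta\Phi=4|H'|^2-4\pi\sum_j\delta_{z_j},\qquad\Delta|w|^2=4|w'|^2\geq0.
\]

Apply Green's identity to $\Phi$ and $|w|^2$ on the half-disc $|z|\leq R$, $\re z\geq0$. The diameter contributes nothing. On the arc, $\Phi$ and its gradient are $O(e^{2A\re z})$, while $|w|^2$ and its gradient are $O(R^{-2}e^{-2Y\re z})$; here $R$ is large, and the constants may depend on $H$ and $w$. Letting $R\to\infty$ and writing $z=u+it$, we get
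\begin{equation}\label{eqn:green}
0\leq\iint_{u>0}\Phi\,\Delta|w|^2\,du\,dt=4\iint_{u>0}|wH'|^2\,du\,dt-4\pi\sum_j|w(z_j)|^2.
\end{equation}

Now $wH'=e^{-(Y-A)z}g(z)$, where $g(z)=e^{-Az}H'(z)/(1+z)$ is a rational function which vanishes at infinity and has all of its poles in $\re z<0$. Such a function is the Laplace transform of a function in $L^2(0,\infty)$. By Plancherel's theorem, $\int_\R|g(u+it)|^2\,dt$ is therefore nonincreasing for $u\geq0$, and
\[
\iint_{u>0}|wH'|^2\,du\,dt\leq\frac1{2(Y-A)}\int_\R|g(it)|^2\,dt=\frac1{2(Y-A)}\int_\R\frac{(P(t)-A)^2}{1+t^2}\,dt.
\]
Together with \eqref{eqn:green}, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:LFZDE}
If $\log y\geq4A_m+2$, then
\[
\sum_\rho\frac{y^{\beta-1}}{1+\gamma^2}\ll m^2.
\]
\end{proposition}

\begin{proof}
Let $Y=\frac12\log y\geq2A_m+1$ and $\sigma=1+1/Y$. By (A) and Chebyshev's bound, we have $\psi_m(v):=\sum_{n\leq v}\Lambda_m(n)\ll mv$. Since $-\frac1s\frac{L_m'}{L_m}(s)=\int_0^\infty\psi_m(e^u)e^{-su}\,du$, Plancherel's theorem gives
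\[
\int_\R\Big|\frac{L_m'}{L_m}(\sigma+it)\Big|^2\frac{dt}{\sigma^2+t^2}=2\pi\int_0^\infty|\psi_m(e^u)|^2e^{-2\sigma u}\,du\ll m^2Y.
\]
Apply Lemma \ref{lem:green} to the points $z_\rho=\sigma-\overline\rho$, with $A=A_m$. Then $P(t)$ is the left side of \eqref{eqn:hadamard}, so
\[
\int_\R\frac{(P(t)-A_m)^2}{1+t^2}\,dt\ll m^2Y+m^2\ll m^2(Y-A_m).
\]
Finally, $e^{-2Y\re z_\rho}=e^{-2}y^{\beta-1}$ and $|1+z_\rho|^2\leq9+\gamma^2$.
\end{proof}

\begin{remark}
Proposition \ref{prop:LFZDE} is weaker in the height aspect than the density estimate in \cite{T21}, but this costs us nothing. Counting zeros by Green's identity is in the tradition of Jensen's formula and Littlewood's lemma. The product in $H$ corresponds here to the inner function $\xi_m(\sigma-z)/\xi_m(\sigma+z)$, whose analogue for $\zeta(s)$ is well known (see \cite{Lagarias}). The function $v-1-\log v$ supplies positivity in a similar way in the sum rules of Killip and Simon \cite{KS}.
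\end{remark}

\section{A uniform prime number theorem}\label{sec:PNT}

Let $\phi$ be smooth with compact support in $(1,\infty)$, and let $\widetilde\phi(s)=\int_0^\infty\phi(y)y^{s-1}\,dy$. We use the explicit formula in the form
\begin{equation}\label{eqn:explicit}
\sum_n\Lambda_m(n)\phi(n)=-\sum_\omega\widetilde\phi(\omega).
\end{equation}
Here $\omega$ runs over all zeros of $L_m$, namely the $\rho$ and the trivial zeros $-\kappa_j-2\ell$ with $0\leq j\leq m$ and $\ell\geq0$. To verify \eqref{eqn:explicit}, note that $L_m$ is entire of order at most one, so its Hadamard factorization gives
\[
\sum_n\frac{\Lambda_m(n)\log n}{n^s}=\Big(\frac{L_m'}{L_m}\Big)'(s)=-\sum_\omega\frac1{(s-\omega)^2}=-\sum_\omega\int_1^\infty y^{\omega-s-1}\log y\,dy
\]
on the line $\sigma=2$. Multiply by the Mellin transform of $\phi(y)/\log y$, which decays rapidly, and integrate along this line. Termwise integration is justified by $|2-\omega|\leq(1+|t|)|s-\omega|$, and Mellin inversion yields \eqref{eqn:explicit}.

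\begin{proof}[Proof of Proposition \ref{prop:PNT}]
Let $\delta=M^{-3}$. Since $x\geq(kqM)^{20}$, we have $\delta x\geq x^{3/4}$. Choose a smooth function $h\colon\R\to[0,1]$ supported in $[\delta,1]$, equal to $1$ on $[2\delta,1-\delta]$, and satisfying $h^{(j)}\ll\delta^{-j}$ for $j\leq3$. Put $\phi(y)=h(y/x)/\log y$.

By the Brun--Titchmarsh inequality, only $O(\delta\pi(x))$ primes $p\leq x$ have $h(p/x)\neq1$. The prime divisors of $q$ and the higher prime powers up to $x$ number $O(\sqrt x)$, which is also $O(\delta\pi(x))$. Hence (A) gives
\[
\sum_{\substack{p\leq x\\p\nmid q}}U_m(\cos\theta_p)=\sum_n\Lambda_m(n)\phi(n)+O\Big(\frac{\pi(x)}{M^2}\Big).
\]
We apply \eqref{eqn:explicit}. The trivial zeros contribute $O(m\int\phi(y)\,dy/y)=O(m)$, which is acceptable.

For each $\rho$, the function $u\mapsto\phi(e^u)e^{\beta u}$ is supported in an interval of length $\log(1/\delta)\leq1/\delta$. It and its first three derivatives are $O(\delta^{-3}x^\beta/\log x)$. Integration by parts therefore gives
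\[
\widetilde\phi(\rho)=\int_\R\phi(e^u)e^{\beta u}e^{i\gamma u}\,du\ll M^{12}\pi(x)\frac{x^{\beta-1}}{(1+|\gamma|)^3}.
\]
If $c_3$ is large enough, then every $\rho$ satisfies
\[
\frac{x^{(\beta-1)/2}}{1+|\gamma|}\leq M^{-16}.
\]
This is clear when $|\gamma|\geq M^{16}$. Otherwise Proposition \ref{prop:ZFR} gives $1-\beta\gg1/(M\log(kqM))$, and the claim follows from \eqref{eqn:range}. For large $c_3$, \eqref{eqn:range} and \eqref{eqn:Am} also allow us to take $y=\sqrt x$ in Proposition \ref{prop:LFZDE}. Consequently
\[
\sum_\rho|\widetilde\phi(\rho)|\ll\frac{\pi(x)}{M^4}\sum_\rho\frac{x^{(\beta-1)/2}}{1+\gamma^2}\ll\frac{m^2\pi(x)}{M^4}\leq\frac{\pi(x)}{M^2}.\qedhere
\]
\end{proof}

\end{document}
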